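# Ceresa cycles of Fermat curves have infinite order modulo algebraic equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Ceresa cycle of every Fermat curve of degree at least 4 has infinite order modulo algebraic equivalence. For $p\ge5$ we prove the same for every non-hyperelliptic Galois cover of the line of positive genus that has three branch points and $p$-power degree. This includes all non-hyperelliptic Fermat quotients of prime degree. We also bound from below the ranks of the Griffiths groups of these Jacobians over $\mathbb Q$ and $\mathbb Q(\mu_p)$. The proof evaluates the $p$-adic Abel–Jacobi class on one commutator in the absolute Galois group.

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g$, embedded in its Jacobian $J$ by means of a base point. The Ceresa cycle
$$\operatorname{Cer}(C)=[C]-[-1]_*[C]$$
is homologically trivial. Its class in the Griffiths group $\operatorname{Griff}_1(J)$, the group of homologically trivial 1-cycles modulo algebraic equivalence, does not depend on the base point. This class vanishes for hyperelliptic curves. Ceresa [Ce] proved that it has infinite order for a very general curve of genus at least 3.

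Deciding the question for a given curve is much harder. The classical test case is the Fermat curve $F_N: x^N+y^N=1$.

### Previous results

* Harris [Ha] proved that $\operatorname{Cer}(F_4)$ is not algebraically trivial, and Bloch [Bl] proved that it has infinite order in the Griffiths group. Kimura [Ki] treated Fermat quotients of small degree, notably the Klein quartic.
* Otsubo [Ot] verified numerically that $\operatorname{Cer}(F_N)$ is not algebraically trivial for $4\le N\le1000$. He reduced infinite order to an unproved irrationality statement about values of ${}_3F_2$. Tadokoro [Ta] obtained similar results for certain Fermat quotients.
* Darmon, Rotger and Sols [DRS] and Eskandari [E] attached points of $J$ to the fundamental group and the modified diagonal cycle, and [E] asks when these points have infinite order. Using such points and a theorem of Gross and Rohrlich [GR], Eskandari and Murty [EM] proved that $\operatorname{Cer}(F_N)$ has infinite order modulo *rational* equivalence when $N$ has a prime factor greater than 7. Nemoto [Ne] extended this to certain quotients. Points of $J$ are algebraically trivial cycles, so this method does not reach the Griffiths group.
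* Shnidman and Sweeting [SS] recently proved infinite order in the Griffiths group for a positive proportion of plane curves of each degree at least 4. Their criterion needs a semistable reduction whose dual graph is not a tree. Fermat curves and their quotients have no such reduction, since their Jacobians have complex multiplication.

As far as I know, infinite order in the Griffiths group was known for only finitely many Fermat curves of prime degree.

### New results

**Theorem A.** *For every $N\ge4$, the cycle $\operatorname{Cer}(F_N)$ has infinite order modulo algebraic equivalence.*

When $4\mid N$ this follows from Bloch's theorem, which we use.

**Theorem B.** *Let $p\ge5$ be prime. Let $C\to\mathbb P^1$ be a connected Galois cover, unramified outside $\{0,1,\infty\}$, whose group is a $p$-group. Then exactly one of the following holds:*

1. *$C$ is rational;*
2. *$C$ is a hyperelliptic curve $y^{p^n}=x(1-x)$ with $n\ge1$;*
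3. *$\operatorname{Cer}(C)$ has infinite order modulo algebraic equivalence.*

*In particular, a curve $y^p=x^a(1-x)^b$ with $p\nmid ab(a+b)$ has torsion Ceresa cycle modulo algebraic equivalence if and only if it is hyperelliptic.*

The statement fails for $p=3$, by the cyclic cover of degree 9 of Beauville and Schoen [BS].

For a number field $k$, let $\operatorname{rk}(C/k)$ be the dimension of the subspace of $\operatorname{Griff}_1(J_{\mathbb C})\otimes\mathbb Q$ spanned by cycles defined over $k$.

**Theorem C.** *As the prime $p$ tends to infinity,*
$$\operatorname{rk}(F_p/\mathbb Q(\mu_p))\ge(\tfrac16-o(1))\,p^4,\qquad \operatorname{rk}(F_p/\mathbb Q)\ge(\tfrac16-o(1))\,p^3 .$$
*If $C: y^p=x^a(1-x)^b$ is non-hyperelliptic of genus $g=(p-1)/2$, then*
$$\operatorname{rk}(C/\mathbb Q(\mu_p))\ge\frac{g^2-1}{12}-g,\qquad \operatorname{rk}(C/\mathbb Q)\ge\frac1{2g}\Big(\frac{g^2-1}{12}-g\Big).$$

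Let $W_k\subset J$ be the image of $C^k$.

**Corollary D.** *For the curves of Theorem A and Theorem B(3), the cycles $W_k-[-1]_*W_k$ with $1\le k\le g-2$, and the Gross–Kudla–Schoen modified diagonal cycle in $C^3$, have infinite order modulo algebraic equivalence.*

### Method

The Galois group of $\mathbb Q(\mu_N)$ acts on $H^1(F_N)$ through characters. An Abel–Jacobi cocycle therefore has a well-defined value on any commutator. By a theorem of Hain and Matsumoto [HM], this value for the Ceresa cycle can be read off from the action on $\pi_1(\mathbb P^1-\{0,1,\infty\})$.

We show that its components, for all $N=p^n$ at once, are governed by one power series in four variables. This is a second-order analogue of Ihara's power series for Jacobi sums [Ih1]. For the commutator of Galois elements of weights 3 and 5, studied by Ihara in [Ih2], we compute the leading term of the series. Up to trivial factors it is an explicit cubic, and its nonvanishing modulo $p$ gives the theorems.

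The arithmetic input is the surjectivity of two Soulé characters, one of which rests on the theorem $K_8(\mathbb Z)=0$ [DEKM]. The argument is $p$-adic and does not prove Otsubo's irrationality statement.

We use two standard facts throughout. Algebraic equivalence of cycles over $\overline{\mathbb Q}$ can be tested over $\overline{\mathbb Q}$ or over $\mathbb C$. A finite map $C'\to C$ of degree $d$ sends $\operatorname{Cer}(C')$ to $d\operatorname{Cer}(C)$, so infinite order passes from $C$ to every cover $C'$.

## 2. From cycles to a power series

In §§2–4, $p$ is an odd prime, and either $N\ge5$ is a power of $p$ or $(N,p)=(6,3)$. Put $K=\mathbb Q(\mu_N)$ and $E=\mathbb Q_p(\zeta)$, where $\zeta$ is a primitive $N$th root of unity. Then $[E:\mathbb Q_p]=[K:\mathbb Q]$. Put
$$\mathcal G=\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q(\mu_{p^\infty}))\subset G_K .$$

### 2.1. Characters

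Let $\Pi$ be the geometric étale fundamental group of $\mathbb P^1-\{0,1,\infty\}$ at the tangential base point $\overrightarrow{01}$. It is free profinite on loops $x,y$ around $0,1$. Put $z=(xy)^{-1}$. An element $\sigma\in G_{\mathbb Q}$ acts by
$$\sigma(x)=x^{\chi(\sigma)},\qquad \sigma(y)=f_\sigma^{-1}y^{\chi(\sigma)}f_\sigma,\qquad f_\sigma\in[\Pi,\Pi],$$
and $\sigma(z)$ is conjugate to $z^{\chi(\sigma)}$. Here $\chi$ is the cyclotomic character; see [Ih3].

The curve $F_N$ is the cover with group $G=\Pi^{\rm ab}/N=\mu_N^2$. We base it at the rational cusp $(0,1)$. A character of $G$ is a triple $\alpha=(a,b,c)\in(\mathbb Z/N)^3$ with sum zero; it sends $x,y,z$ to $\zeta^a,\zeta^b,\zeta^c$. One has
$$H^1(F_{N,\overline{\mathbb Q}},E)=\bigoplus_\alpha E\eta_\alpha ,$$
where $\alpha$ runs over the triples with three nonzero entries and $\eta_\alpha$ is an $\alpha$-eigenvector. Each line is $G_K$-stable. The cup product of $\eta_\alpha$ and $\eta_\beta$ is nonzero exactly when $\alpha+\beta=0$.

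Write $\langle a\rangle$ for the least nonnegative residue modulo $N$. A triple with nonzero entries is *positive* if $\langle a\rangle+\langle b\rangle+\langle c\rangle=N$. Exactly one of $\pm\alpha$ is positive. For a suitable identification of roots of unity, the positive characters are those occurring in $H^0(F_N,\Omega^1)$.

For a character $v=(a,b,c)$ of order $N$, let $C_v=F_N/\ker v$. This is the cyclic cover of degree $N$ with exponents $a,b,c$ at $0,1,\infty$. Its cohomology is spanned by those $\eta_\alpha$ for which $\alpha$ is a multiple of $v$.

**Definition.** A $3\times3$ matrix $M$ over $\mathbb Z/N$, with rows $\alpha_i=(a_i,b_i,c_i)$, is *admissible* if its entries are nonzero and all its row and column sums vanish. It has *level three* if, for some $h\in(\mathbb Z/N)^\times$, all rows of $hM$ are positive.

For admissible $M$, put $\omega_M=\eta_{\alpha_1}\wedge\eta_{\alpha_2}\wedge\eta_{\alpha_3}$.

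### 2.2. Evaluating Abel–Jacobi classes

Fix $\sigma,\tau\in\mathcal G$, to be chosen later, and put $\varphi=\sigma\tau\sigma^{-1}\tau^{-1}$. Let $C$ be $F_N$ or some $C_v$, with Jacobian $J$. Put
$$H=V_pJ,\qquad V=(\wedge^3H)(-1)=H^{2g-3}(J_{\overline{\mathbb Q}},\mathbb Q_p(g-1)).$$
Since $G_K$ acts on $H\otimes E$ by characters, $\varphi$ acts trivially on $H$ and $V$.

A homologically trivial 1-cycle $Z$ on $J$, defined over a number field $L$, has a $p$-adic Abel–Jacobi class in $H^1(G_L,V)$. Choose a cocycle $\xi$ representing it and $m\ge1$ with $\varphi^m\in G_L$. Set
$$c_\varphi(Z)=\xi(\varphi^m)/m\in V .$$
This is independent of $\xi$, $m$ and $L$. It is additive in $Z$ and commutes with pushforward by homomorphisms between these Jacobians.

Fix a basis of $\mathbb Q_p(1)$. If the rows of $M$ occur in $H^1(C)$, then $\omega_M$ is a linear form $V\to E$. Define
$$\mathfrak c(M)=\omega_M\big(c_\varphi(\operatorname{Cer}F_N)\big).$$
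By functoriality, $\mathfrak c(M)=\deg(F_N/C)\cdot\omega_M(c_\varphi(\operatorname{Cer}C))$.

The next lemma is a form of the coniveau argument of Griffiths and Bloch.

**Lemma 2.1.** *Suppose that $M$ has level three and its rows occur in $H^1(C)$. Then $\omega_M\circ c_\varphi$ vanishes on algebraically trivial cycles. In particular, if $\mathfrak c(M)\ne0$, then $\operatorname{Cer}(C)$ has infinite order in $\operatorname{Griff}_1(J)$.*

*Proof.* An algebraically trivial cycle is a sum of cycles $\Gamma_*D$, where $D$ is a divisor of degree zero on a smooth projective curve $C'$ and $\Gamma$ is a correspondence. Take all of these over a number field containing $K$. By functoriality of the Abel–Jacobi map, $c_\varphi(\Gamma_*D)$ lies in $\Gamma_*V_p(\operatorname{Jac}C')$. So it suffices to show that the Galois-equivariant map
$$\Gamma^*:\ (\wedge^3H^1(C,E))(1)\to H^1(C',E)$$
kills the stable line $E\omega_M$.

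Fix a place above $p$. The Hodge–Tate decomposition
$$H^1(C,\mathbb Q_p)\otimes\mathbb C_p=\big(H^1(C,\mathcal O)\otimes\mathbb C_p\big)\oplus\big(H^0(C,\Omega^1)\otimes\mathbb C_p(-1)\big)$$
is $G$-equivariant. Every identification of $N$th roots of unity comes from an embedding $E\to\mathbb C_p$. Since $M$ has level three, one such embedding puts all three $\eta_{\alpha_i}$ in the first summand. Hence $\mathbb C_p(1)$ is a summand of $E\omega_M\otimes_{\mathbb Q_p}\mathbb C_p$.

Only $\mathbb C_p$ and $\mathbb C_p(-1)$ occur for $H^1(C',E)$. Thus $\Gamma^*$ is not injective on $E\omega_M$, and so it vanishes there. ∎

### 2.3. An action on the affine line

Let
$$R=\mathbb Z_p[[A_1-1,B_1-1,A_2-1,B_2-1]],$$
and let $I$ be the ideal generated by the four variables. Put $\varepsilon=1$ if $N$ is a power of $p$, and $\varepsilon=-1$ if $N=6$. Define a continuous representation $\rho_u:\Pi\to GL_3(R[[u_1,u_2,u_3]])$ by
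$$\rho_u(x)=\begin{pmatrix}A_1A_2&0&0\\0&\varepsilon A_2&0\\0&0&1\end{pmatrix},\qquad \rho_u(y)=\begin{pmatrix}B_1B_2&u_1&u_3\\0&B_2&u_2\\0&0&1\end{pmatrix}.$$

Consider the upper triangular matrices with diagonal entries in $R$ whose $(1,2)$, $(2,3)$, $(1,3)$ entries lie in $Ru_1$, $Ru_2$, $Ru_3+Ru_1u_2$. They form a closed subring containing the image of $\rho_u$. In particular, the $u_i$ can be specialized to elements of any $R$-algebra.

The image has a pro-$p$ subgroup of index at most 2. Hence, for $\sigma\in\mathcal G$, raising to the power $\chi(\sigma)$ fixes each of its elements. So $\rho_u(\sigma x)=\rho_u(x)$, and $\rho_u(\sigma y)$ is the conjugate of $\rho_u(y)$ by $\rho_u(f_\sigma)$. It follows that
$$\rho_u\circ\sigma=\rho_{u\cdot\sigma},\qquad u\cdot\sigma=(U_1u_1,\ U_2u_2,\ U_3u_3+U_4u_1u_2)$$
with $U_i=U_i(\sigma)\in R$. This is a right action, and $U_1,U_2,U_3$ are characters $\mathcal G\to R^\times$.

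On the parameter $t=u_3/(u_1u_2)$, the element $\sigma$ acts by
$$t\mapsto\lambda_\sigma t+\mu_\sigma,\qquad \lambda_\sigma=\frac{U_3}{U_1U_2},\quad \mu_\sigma=\frac{U_4}{U_1U_2}.$$
Define
$$\Theta=(\lambda_\sigma-1)\mu_\tau-(\lambda_\tau-1)\mu_\sigma\in R .$$
Composing the four affine maps gives
$$U_1(\varphi)=U_2(\varphi)=U_3(\varphi)=1,\qquad U_4(\varphi)=-\Theta/(\lambda_\sigma\lambda_\tau).\tag{1}$$

For admissible $M$, let $\Theta(M)\in E$ be the value of $\Theta$ at
$$A_i=\varepsilon\zeta^{a_i},\qquad B_i=\zeta^{b_i}\qquad(i=1,2).$$
If $N=6$ we require $a_1,a_2$ odd and $b_1,b_2$ even, so that these four values are cube roots of unity. Note that for $N=p^n$ the series $\Theta$ does not depend on $n$.

**Proposition 2.2.** *We have $\mathfrak c(M)\ne0$ if and only if $\Theta(M)\ne0$.*

*Proof.* Let $\pi$ be the geometric fundamental group of $F_N$, and let $\theta\in\wedge^2H$ be the polarization. Since $\varphi$ acts trivially on $H$, the rule $w\mapsto\varphi(w)w^{-1}$ induces the Johnson map
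$$j:H\to\wedge^2H/\mathbb Q_p\theta .$$
The target is the second graded piece of the lower central series of the pro-$p$ quotient of $\pi$, tensored with $\mathbb Q_p$.

Hain and Matsumoto [HM, Theorem 3] identify the Abel–Jacobi class of the Ceresa cycle of a pointed curve of genus at least 3 with its Johnson class. Evaluated at $\varphi$, their theorem says that, up to a fixed nonzero scalar, $j(w)$ is the contraction of $c_\varphi(\operatorname{Cer}F_N)$ with the Poincaré dual of $w$.

Specialize $\rho_u$ at $M$. Admissibility implies that each of $\rho_u(x),\rho_u(y),\rho_u(z)$ has three distinct eigenvalues in $\mu_N$, and so has order dividing $N$. The restriction of $\rho_u$ to $\ker(\Pi\to G)$ therefore factors through $\pi$. It has the form
$$\rho_u(w)=\begin{pmatrix}1&u_1e_1(w)&u_3e_3(w)+u_1u_2e_4(w)\\0&1&u_2e_2(w)\\0&0&1\end{pmatrix}.$$
Setting two of the $u_i$ equal to zero shows that $e_1,e_2,e_3$ are homomorphisms $\pi\to E$. They are eigenvectors for $G$ with characters $\alpha_1$, $\alpha_2$ and $\alpha_1+\alpha_2=-\alpha_3$. Each is nonzero on the commutator of $x$ and $y$, because the $a_i$ are nonzero. So they are nonzero multiples of $\eta_{\alpha_1},\eta_{\alpha_2},\eta_{-\alpha_3}$.

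Take $u=(1,1,0)$. The commutator of $w,w'\in\pi$ maps to a central matrix with corner entry $(e_1\wedge e_2)(w,w')$. By (1), $\varphi(w)w^{-1}$ maps to a central matrix with corner entry $U_4(\varphi)e_3(w)$. Thus
$$(e_1\wedge e_2)(j(w))=U_4(\varphi)\,e_3(w).$$
By linearity this holds for all $w\in H\otimes E$. Take $w$ Poincaré dual to $\eta_{\alpha_3}$. Then $e_3(w)\ne0$, and the left side is a nonzero multiple of $\mathfrak c(M)$. The result follows from (1). ∎

## 3. The leading term of $\Theta$

In this section $\varepsilon=1$. Identify $\operatorname{gr}_IR$ with $\mathbb Z_p[a_1,b_1,a_2,b_2]$, where $a_i,b_i$ now denote the classes of $A_i-1,B_i-1$. We regard them as entries of a generic matrix with vanishing row and column sums. Put
$$a=a_1+a_2,\qquad b=b_1+b_2,\qquad s_i=a_i+b_i,\qquad s=a+b .$$

For a matrix $M$ with vanishing row and column sums, define
$$P(M)=\prod_{(i,j,k)\ \rm even}(a_i+b_j+c_k)-\prod_{(i,j,k)\ \rm odd}(a_i+b_j+c_k),$$
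where $(i,j,k)$ runs over the permutations of $(1,2,3)$. This cubic is alternating in the rows and in the columns. Explicitly,
$$\begin{aligned}P={}&4a_1^3+6a_1^2a_2-6a_1a_2^2-4a_2^3\\&+(6a_1^2+6a_1a_2-3a_2^2)b_1+(3a_1^2-6a_1a_2-6a_2^2)b_2\\&-(6a_1+3a_2)b_1^2-6(a_1-a_2)b_1b_2+(3a_1+6a_2)b_2^2\\&-4b_1^3-6b_1^2b_2+6b_1b_2^2+4b_2^3 .\end{aligned}$$
For triples $r,v$ with sum zero, let $r\otimes v$ be the matrix with rows $r_iv$. Then
$$P(r\otimes v)=\Delta(r)\Delta(v),\qquad \Delta(r)=(r_1-r_2)(r_2-r_3)(r_3-r_1).\tag{2}$$

**Theorem 3.1.** *For every odd prime $p$ there are $\sigma,\tau\in\mathcal G$ such that*
$$\Theta=(A_1-1)(A_2-1)(B_1B_2-1)(A_1A_2B_1B_2-1)\,\Theta_0,$$
*where $\Theta_0\in I^3$ and its class in $I^3/I^4$ is a unit of $\mathbb Z_p$ times $P$.*

### 3.1. The four factors

**Lemma 3.2.** *For any $\sigma,\tau\in\mathcal G$, the product of the four displayed factors divides $\Theta$.*

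*Proof.* The factors are pairwise non-associate primes of the factorial ring $R$. Fix one, and work over the fraction field of the quotient ring. Write $\rho_t=\rho_{(1,1,t)}$. Then $\rho_t\circ\sigma$ is conjugate to $\rho_{\lambda_\sigma t+\mu_\sigma}$ by a diagonal matrix.

In each case below we give a property of the isomorphism class of $\rho_t$ that holds for exactly one $t$.

* If $A_1=1$: the first diagonal character is a quotient of $\rho_t$. This holds exactly when $tB_2(B_1-1)=-1$.
* If $A_2=1$: $\rho_t$ has a nonzero invariant vector. This holds exactly when $t(B_2-1)=1$.
* If $B_1B_2=1$: $\rho_t(y)-1$ has rank one. This holds exactly when $t(B_2-1)=1$.
* If $A_1A_2B_1B_2=1$: $\rho_t(xy)-1$ has rank one. This holds exactly when $t(A_2B_2-1)=A_2$.

Precomposition with an element of $\mathcal G$ preserves the diagonal characters and the conjugacy classes of $\rho_t(y)$ and $\rho_t(xy)$. It therefore preserves each property. So the affine maps attached to $\sigma$ and $\tau$ have a common fixed point, and $\Theta$ vanishes modulo the chosen factor. ∎

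### 3.2. Two Galois elements

Let $\Pi_p$ be the maximal pro-$p$ quotient of $\Pi$, and let $\Pi_p(m)$ be its lower central series. The associated graded object is the free $\mathbb Z_p$-Lie algebra $\mathcal L$ on the classes $X,Y$ of $x,y$. Put $W=[X,Y]$. Juxtaposition denotes the adjoint action, so that $YXW=[Y,[X,W]]$.

For odd $m\ge3$, the Soulé character $\kappa_m:\mathcal G\to\mathbb Z_p$ is, modulo $p^n$, the Kummer character of
$$\prod_{i\in(\mathbb Z/p^n)^\times}(1-\zeta_{p^n}^i)^{i^{m-1}} .$$
For $\gamma\in G_{\mathbb Q}$ it satisfies $\kappa_m(\gamma\sigma\gamma^{-1})=\chi_p(\gamma)^m\kappa_m(\sigma)$, where $\chi_p$ is the $p$-adic cyclotomic character. We use two known results.

**(S1)** (Anderson, Coleman, Ihara–Kaneko–Yukinari; see [IKY], [Ih3].) The group $\Pi_p'/\Pi_p''$ is free of rank one over $\mathbb Z_p[[\Pi_p^{\rm ab}]]\subset\mathbb Q_p[[X,Y]]$, where $x=e^X$ and $y=e^Y$. An element $\sigma\in\mathcal G$ acts on it as multiplication by
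$$\exp\Big(\pm\sum_{m\ge3\ \rm odd}\frac{\kappa_m(\sigma)}{(1-p^{m-1})\,m!}\big((X+Y)^m-X^m-Y^m\big)\Big).$$
The sign depends on conventions and plays no role.

**(S2)** *The characters $\kappa_3$ and $\kappa_5$ are surjective for every odd $p$.*

We recall how (S2) follows from the literature; compare [IS]. Put $\epsilon_m=\prod_i(1-\zeta_p^i)^{i^{m-1}}$. Its class modulo $p$th powers is fixed by complex conjugation. So if it is not a $p$th power in $\mathbb Q(\mu_p)$, it does not become one in $\mathbb Q(\mu_{p^\infty})$, and $\kappa_m$ is surjective.

If $p-1$ divides $m-1$, then $\epsilon_m$ equals $p$ modulo $p$th powers, and we are done. Otherwise $\epsilon_m$ generates, modulo $p$th powers, the $\omega^{1-m}$-component of the cyclotomic units, where $\omega$ is the Teichmüller character. By Mazur–Wiles [MW], it is not a $p$th power if the same component of the $p$-class group of $\mathbb Q(\mu_p)$ vanishes. That component, reduced modulo $p$, is a quotient of $K_{2m-2}(\mathbb Z)$ [Ku, So]. It vanishes for $m=3$ by Kurihara [Ku], and for $m=5$ because $K_8(\mathbb Z)=0$ [DEKM].

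Now suppose that $f_\sigma$ maps into $\Pi_p(m)$, with $m\ge2$ and class $\psi\in\mathcal L_m$. Then $\sigma$ changes the commutator of $x$ and $y$ by an element with class $XY\psi$ in degree $m+2$. Comparing with (S1) gives, modulo $\mathcal L''\otimes\mathbb Q_p$,
$$\psi\equiv\begin{cases}0&m\text{ even},\\[4pt] \pm\dfrac{\kappa_m(\sigma)}{(1-p^{m-1})(m-1)!}\cdot\dfrac{(X+Y)^m-X^m-Y^m}{mXY}\,W&m\text{ odd}.\end{cases}\tag{3}$$
The ideal $\mathcal L''$ is zero in degrees at most 4. In degree 5 it is spanned by $[W,XW]$ and $[W,YW]$. Hence $f_\sigma$ always maps into $\Pi_p(3)$, and it maps into $\Pi_p(5)$ if $\kappa_3(\sigma)=0$.

A group is not a union of two proper subgroups. So by (S2) we can choose $\sigma\in\mathcal G$ with both $\kappa_3(\sigma)$ and $\kappa_5(\sigma)$ units. Choose $\gamma\in G_{\mathbb Q}$ with $\chi_p(\gamma)=2$. Following a construction of Sharifi [Sh], put
$$\tau=\gamma\sigma\gamma^{-1}\sigma^{-8}.$$
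Then $\kappa_3(\tau)=0$ and $\kappa_5(\tau)=24\,\kappa_5(\sigma)$. The factor 24 cancels the $4!$ in (3), which matters for $p=3$.

Thus $f_\sigma$ and $f_\tau$ have classes $k\psi_3$ and $k'\psi_5$, where $k,k'\in\mathbb Z_p^\times$ and
$$\psi_3=(X+Y)W,\qquad \psi_5=(X+Y)(X^2+YX+Y^2)W+[W,(lX+l'Y)W]$$
for some $l,l'\in\mathbb Q_p$. Lemma 3.2 will determine $l$ and $l'$.

### 3.3. Proof of Theorem 3.1

Give the variables $A_i-1$, $B_i-1$, $u_i$ degree one. The linear terms of $\rho_u(x)$ and $\rho_u(y)$ are
$$X=\begin{pmatrix}a&0&0\\0&a_2&0\\0&0&0\end{pmatrix},\qquad Y=\begin{pmatrix}b&u_1&u_3\\0&b_2&u_2\\0&0&0\end{pmatrix}.$$
If $f\in\Pi_p(m)$ has class $\psi$, then $\rho_u(f)\equiv1+\psi(X,Y)$ modulo degree $m+1$. Therefore
$$\rho_u(f^{-1}yf)\equiv\rho_u(y)+[Y,\psi]\quad\text{modulo degree }m+2.$$

Write $(n_1,n_2;n_3)$ for the strictly upper triangular matrix with entries $n_1,n_2,n_3$ in positions $(1,2),(2,3),(1,3)$. Evaluate the polynomial matrix $[Y,\psi]$ at $u=(1,1,t)$, and write the result as $(d_1,d_2;d_3t+d_4)$. The corresponding Galois element then satisfies
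$$\lambda-1\equiv d_3-d_1-d_2\pmod{I^{m+1}},\qquad \mu\equiv d_4\pmod{I^m}.\tag{4}$$
The two right sides are homogeneous of degrees $m$ and $m-1$.

At $u=(1,1,t)$ we have $W=(a_1,a_2;at)$, and for $n=(n_1,n_2;n_3)$,
$$Xn=(a_1n_1,a_2n_2;an_3),\qquad Yn=(b_1n_1,b_2n_2;bn_3+n_2-n_1).$$
Hence
$$Y(X+Y)n=\big(b_1s_1n_1,\ b_2s_2n_2;\ bsn_3+(b+s_2)n_2-(b+s_1)n_1\big).\tag{5}$$

Taking $n=W$, the two forms in (4) for $\psi_3$ are
$$\lambda_3=abs-a_1b_1s_1-a_2b_2s_2,\qquad \mu_3=(b+s_2)a_2-(b+s_1)a_1 .$$

Put $q=a^2+ab+b^2$ and $q_i=a_i^2+a_ib_i+b_i^2$. Then
$$(X^2+YX+Y^2)W=(q_1a_1,\ q_2a_2;\ qat+\mu_3),$$
$$[W,(lX+l'Y)W]=\big(0,0;\ a_1a_2\,(l(a_2-a_1)+l'(b_2-b_1))\big).$$
By (5), the two forms for $\psi_5$ are $\lambda_5$ and $\mu_5+a_1a_2b\,\delta$, where
$$\begin{aligned}\lambda_5&=abs\,q-a_1b_1s_1q_1-a_2b_2s_2q_2,\\ \mu_5&=bs\mu_3+(b+s_2)a_2q_2-(b+s_1)a_1q_1+\tfrac12a_1a_2b\,(b_2-b_1-a_2+a_1),\\ \delta&=(l+\tfrac12)(a_2-a_1)+(l'-\tfrac12)(b_2-b_1).\end{aligned}$$

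Put $Q=q+q_1+q_2$ and $D=a_1b_2-a_2b_1$. Expanding in $b_1,b_2$ verifies the three polynomial identities
$$6\lambda_5=5Q\lambda_3-DP,\qquad 6\mu_5=5Q\mu_3+aP,\qquad a\lambda_3+D\mu_3=3a_1a_2bs .$$
Together they give
$$\lambda_3\mu_5-\lambda_5\mu_3=\tfrac16P\,(a\lambda_3+D\mu_3)=\tfrac12a_1a_2bs\,P .$$
So $\Theta\in I^7$, and its class in $I^7/I^8$ is
$$kk'\,a_1a_2b\,\big(\tfrac12sP+\lambda_3\delta\big).$$

By Lemma 3.2 this form is divisible by $s$. But $\lambda_3\equiv s_1(a_2b_2-a_1b_1)\not\equiv0\pmod s$, so $s$ divides the linear form $\delta$. Exchanging the indices 1 and 2 fixes $s$ and negates $\delta$. Hence $\delta=0$.

The four factors in Lemma 3.2 have leading forms $a_1,a_2,b,s$, and $\operatorname{gr}_IR$ is a domain. Therefore $\Theta_0\in I^3$, with leading form $\tfrac12kk'P$. ∎

## 4. Nonvanishing

### 4.1. Prime power degree

Take $\sigma,\tau$ as in Theorem 3.1.

**Proposition 4.1.** *Let $N=p^n$ and let $M$ be admissible. Then $\mathfrak c(M)\ne0$ in each of the following cases.*

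*(a) $P(M)\not\equiv0\pmod p$.*

*(b) $M=r\otimes v$, where each of $r,v\in(\mathbb Z/N)^3$ has distinct entries with sum zero, and at least one of them has entries that are distinct modulo $p$.*

*Proof.* The four factors of Lemma 3.2 do not vanish at an admissible matrix. By Proposition 2.2, $\mathfrak c(M)\ne0$ is therefore equivalent to $\Theta_0(M)\ne0$.

(a) The element $\varpi=\zeta-1$ is a uniformizer of $E$, and $\zeta^i-1\equiv i\varpi\pmod{\varpi^2}$. So $\Theta_0(M)$ is congruent modulo $\varpi^4$ to a unit times $P(M)\varpi^3$, which is nonzero.

(b) Let $T_1,T_2,T_3$ be variables with $T_1T_2T_3=1$. We restrict $\Theta_0$ to a series $\Phi\in\mathbb Z_p[[T_1-1,T_2-1]]$ in one of two ways.

* If the entries of $v$ are distinct modulo $p$, lift them to integers with sum zero, and substitute $A_i=T_i^{v_1}$, $B_i=T_i^{v_2}$.
* Otherwise, lift the entries of $r$ to integers with sum zero, and substitute $A_i=T_1^{r_i}$, $B_i=T_2^{r_i}$.

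The lifts are nonzero because $M$ is admissible. By (2), $\Phi$ begins in degree 3, with leading form a unit times $\Delta$. The number $\Theta_0(M)$ is the value of $\Phi$ at a point where $T_1,T_2,T_3$ are distinct.

Consider instead a point where $T_i=T_j$ is a root of unity of large $p$-power order $N'$, with $i\ne j$. It corresponds to an admissible matrix $M'$ modulo $N'$. We claim that $\mathfrak c(M')=0$.

Under the first substitution, $M'$ has two equal rows, so $\omega_{M'}=0$.

Under the second, the rows of $M'$ occur in $H^1(C_{v'})$, where $v'$ is a permutation of $(1,1,-2)$. This curve is hyperelliptic. Its three ramification points over $0,1,\infty$ differ by $N'$-torsion in the Jacobian. They include our base point and a Weierstrass point. The Ceresa cycle based at a Weierstrass point is zero, so $[N']_*\operatorname{Cer}(C_{v'})=0$. Since $[N']$ acts on $V$ by $N'^3$, the claim follows.

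Thus $\Phi$ has infinitely many zeros on each formal disc $T_i=T_j$. By Weierstrass preparation it vanishes on each disc. So $\Phi$ is divisible by the three non-associate primes $T_i-T_j$. Comparing leading forms gives
$$\Phi=(T_1-T_2)(T_2-T_3)(T_3-T_1)\cdot(\text{a unit}).$$
Hence $\Theta_0(M)\ne0$. ∎

*Remark.* The following consistency check is not used below. The matrix with rows $(a,b,c)$, $(-b,-c,-a)$, $(b-a,c-b,a-c)$ has $P=-7\Delta(a,b,c)$. These are the components involved in contracting the Ceresa class against the cyclic permutation of the coordinates of $F_p$, which produces the Gross–Rohrlich point used in [EM]. The factor 7 matches the hypothesis $p>7$ in [GR].

### 4.2. Degree six

Now let $N=6$, $p=3$ and $\varepsilon=-1$. We use Galois elements of weights 3 and 1.

**Proposition 4.2.** *Let $M$ have rows $(1,2,3)$, $(3,2,1)$, $(2,2,2)$. There are $\sigma,\tau\in\mathcal G$ for which $\mathfrak c(M)\ne0$.*

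*Proof.* **Setup.** Let $\Pi^\sharp\subset\Pi$ be the subgroup of index two freely generated by $x^2$, $y$, $xyx^{-1}$. Through the squaring map, it is the fundamental group of $\mathbb P^1-\{0,\pm1,\infty\}$. It contains every $f_\sigma$, and $\rho_u|_{\Pi^\sharp}$ factors through its pro-3 quotient.

In the graded Lie algebra of that quotient, write the classes of the three generators as $2X$, $Y_0+Y_1$, $Y_0-Y_1$. The linear terms of $\rho_u$ send $X$ to the same matrix as before, and
$$Y_0\mapsto\operatorname{diag}(b,b_2,0)+(0,0;u_3),\qquad Y_1\mapsto(u_1,u_2;0).$$
Formula (4) applies, with $Y=Y_0+Y_1$.

There are two Galois-equivariant maps $\Pi^\sharp\to\Pi$. The inclusion sends $(X,Y_0,Y_1)$ to $(X,Y,0)$. Filling in the puncture $-1$ sends $(x^2,y,xyx^{-1})$ to $(x,y,1)$, and hence sends $(X,Y_0,Y_1)$ to $\frac12(X,Y,Y)$. Both maps send $\sigma(y)$ to $\sigma(y)$. Since $\operatorname{ad}Y$ is injective on $\mathcal L_m$ for $m\ge2$, a leading class $\psi$ of $f_\sigma$ in degree $m\ge2$ satisfies
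$$\psi(X,Y,Y)=2^m\,\psi(X,Y,0).\tag{6}$$

Modulo $A_1A_2B_1B_2-1$, the matrix $\rho_t(xy)-1$ has rank one exactly when $t=t_0:=A_2/(A_2B_2+1)$, which lies in $R$. As in Lemma 3.2, this gives $\mu_\sigma\equiv(1-\lambda_\sigma)t_0$ modulo $A_1A_2B_1B_2-1$. Since $\lambda_\sigma-1\in I^m$, we obtain:
$$\text{the form of degree }m-1\text{ of }\mu_\sigma\text{ is divisible by }s.\tag{7}$$

**Choice of $\sigma$ and $\tau$.** The class of $f_\sigma$ in degree one is killed by the inclusion, so it is a multiple of $Y_1$. Recall that $f_\sigma$ compares the straight path from 0 to 1 with its $\sigma$-conjugate. If $\xi$ is the coordinate on the double cover, the coefficient of the loop around $-1$ is the Kummer cocycle of $1+\xi$ along this path. That function takes the values 1 and 2 at the endpoints. Thus the class is $\pm2\nu(\sigma)Y_1$, where $\nu:\mathcal G\to\mathbb Z_3$ is the Kummer character of 2.

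Modulo 3, $\kappa_3$ is the Kummer character of 3. The numbers 2 and 3 are independent modulo cubes in every abelian extension of $\mathbb Q$. So $(\nu,\kappa_3):\mathcal G\to\mathbb Z_3^2$ is surjective. Choose $\tau$ with $\nu(\tau)$ a unit, and $\sigma$ with $\nu(\sigma)=0$ and $\kappa_3(\sigma)$ a unit.

Since $[Y,Y_1]=(b_1,b_2;0)$, formula (4) shows that $\mu_\tau\in I$ and that $\lambda_\tau-1$ has leading form a unit times $b$.

**The leading term for $\sigma$.** The class of $f_\sigma$ in degree one is zero. By (3) and (6), its class in degree two is a multiple $k_2[Y_0,Y_1]$. The corresponding form of $\mu_\sigma$ is $k_2(b_2-b_1)$, so (7) forces $k_2=0$.

Let $\psi$ be the class in degree three. By (3), $\psi(X,Y,0)=k\psi_3$ with $k$ a unit. By (6), the coefficient of $X^2Y_1$ in $\psi$ is $8k-k=7k$.

Evaluate $\psi$ at $u=(1,1,0)$. The terms without $Y_1$ vanish. The terms linear in $Y_1$ contribute $(h(a_1,b_1),h(a_2,b_2);0)$, where $h$ is a quadratic form with $h(1,0)=7k$. The remaining terms are multiples of $[Y_1,[X,Y_1]]=(0,0;a_2-a_1)$ and $[Y_1,[Y_0,Y_1]]=(0,0;b_2-b_1)$. So the quadratic form of $\mu_\sigma$ is
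$$h(a_2,b_2)-h(a_1,b_1)+b\,\big(l_1(a_2-a_1)+l_2(b_2-b_1)\big)$$
for some constants $l_1,l_2$. On the hyperplane $b_1=b_2$, it equals $(a_2-a_1)(7ka+l_3b)$ for a constant $l_3$. By (7), it equals $7k(a_2-a_1)s$ there.

**Conclusion.** We have $(\lambda_\sigma-1)\mu_\tau\in I^4$. Hence $\Theta\in I^3$, and on $b_1=b_2$ its cubic form is a 3-adic unit times $(a_2-a_1)bs$.

Put $\zeta_3=\zeta^2$. The point attached to $M$ is $(A_1,A_2,B_1,B_2)=(\zeta_3^2,1,\zeta_3,\zeta_3)$. At the exponents $(2,0,1,1)$ the form $(a_2-a_1)bs$ takes the value $-16$, a 3-adic unit. So $\Theta(M)$ is a unit times $(\zeta_3-1)^3$. Proposition 2.2 finishes the proof. ∎

## 5. Proofs of the main results

### Proof of Theorem A

If $d\mid N$, then $F_N$ covers $F_d$. Every $N\ge4$ is divisible by 4, by 6, by 9, or by a prime $p\ge5$. Degree 4 is Bloch's theorem [Bl]. In degrees $p$, 9 and 6, use respectively
$$\begin{pmatrix}1&1&p-2\\1&p-2&1\\p-2&1&1\end{pmatrix},\qquad\begin{pmatrix}1&3&5\\1&5&3\\7&1&1\end{pmatrix},\qquad\begin{pmatrix}1&2&3\\3&2&1\\2&2&2\end{pmatrix}.$$
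All three are admissible with positive rows. The first has $P\equiv54\pmod p$, and the second has $P\equiv-1\pmod 3$. Propositions 4.1(a) and 4.2 give $\mathfrak c(M)\ne0$ in each case, and Lemma 2.1 applies. ∎

### Proof of Theorem B

If the Galois group is not cyclic, its Frattini quotient is $(\mathbb Z/p)^2$. Then $C$ covers $F_p$, and Theorem A applies. The trivial cover is rational.

So let $C=C_v$, with $N=p^n$ and $v=(a,b,c)$ not divisible by $p$. Permuting $v$ or multiplying it by a unit does not change $C$. If an entry is zero, $C$ is rational. If two entries are equal, we may take $v=(1,1,-2)$, which is alternative (2).

Assume from now on that $a,b,c$ are nonzero and distinct modulo $N$. Put
$$\Sigma=\{h\in\mathbb Z/N:\ hv\text{ is positive}\}.$$
By Lemma 2.1, it suffices to find $r\in\Sigma^3$ with sum zero such that $r\otimes v$ satisfies Proposition 4.1(b).

**Case 1: $a,b,c$ are nonzero and distinct modulo $p$.** Passing to a quotient, we may assume $N=p$. Then $p\ge7$ and $|\Sigma|=(p-1)/2$.

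By the theorem of Dias da Silva and Hamidoune [DH], the sums of three distinct elements of $\Sigma$ take at least $\min(p,3|\Sigma|-8)$ values. For $p\ge19$ they take every value, including 0.

For smaller $p$, the table lists every $v$ up to permutation and scaling, together with a suitable $r$.

| $p$ | $v$ | $r$ |
|---|---|---|
| 7 | (1,2,4) | (1,2,4) |
| 11 | (1,2,8) | (1,3,7) |
| 13 | (1,2,10) | (1,4,8) |
| 13 | (1,3,9) | (1,3,9) |
| 17 | (1,2,14) | (1,5,11) |
| 17 | (1,3,13) | (1,4,12) |

**Case 2: $p\mid a$.** Then $b\equiv-c\not\equiv0\pmod p$, so the entries of $v$ are distinct modulo $p$. Scale so that $b=1$. If $ha\ne0$, then $h\in\Sigma$ exactly when $\langle ha\rangle+\langle h\rangle<N$.

Let $d$ be the additive order of $a$, so that $5\le d\le N/5$. Since $d$ is odd, there is an even integer $r_1$ with $d<r_1<3d$ and $r_1a\equiv N/d\pmod N$. It is prime to $p$. Put
$$r_2=\frac{N+d-r_1}2,\qquad r_3=\frac{N-d-r_1}2 .$$
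Then $r_1+r_2+r_3=N$ and $0<r_3<r_2<N/2$. Moreover
$$\langle r_1a\rangle+r_1<\frac N5+\frac{3N}5,\qquad \langle r_2a\rangle=\langle r_3a\rangle=\frac{N-N/d}2<\frac N2 .$$
So all $r_i$ lie in $\Sigma$. They are distinct, since $r_1\in\{r_2,r_3\}$ would give $3r_1=N\pm d\equiv0\pmod p$.

**Case 3: $a,b,c$ are units and $a\equiv b\pmod p$.** Here $n\ge2$, and for every $h\ne0$ exactly one of $\pm h$ lies in $\Sigma$.

We claim that $\Sigma$ meets some nonzero residue class modulo $p$ in a nonempty proper subset. If not, the function $h\mapsto\langle ha\rangle+\langle hb\rangle+\langle hc\rangle$ on $(\mathbb Z/N)^\times$ depends only on $h$ modulo $p$. Let $\vartheta$ be a faithful character of this cyclic group. It is odd and primitive. Summing the function against $\vartheta$ gives
$$\big(\bar\vartheta(a)+\bar\vartheta(b)+\bar\vartheta(c)\big)\sum_h\vartheta(h)\langle h\rangle=0 .$$
The last sum is $NB_{1,\vartheta}$, which is nonzero. So $\vartheta(a/b)$ is a primitive cube root of unity. But $a/b$ has $p$-power order and $p\ne3$. This proves the claim.

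Choose $r_3=\pm p$ in $\Sigma$. Translation by $r_3$ is transitive on each residue class modulo $p$. So there is a unit $r_1\in\Sigma$ with $r_1+r_3\notin\Sigma$. Then $r_2=-r_1-r_3$ lies in $\Sigma$, and $r_1,r_2,r_3$ are distinct modulo $p$. ∎

### Proof of Theorem C

Let $N=p$, and let $C$ be one of the curves in the theorem. Let $\mathcal S$ be the set of admissible matrices of level three, taken up to row order, whose rows occur in $H^1(C)$ and which satisfy $P(M)\ne0$ in $\mathbb F_p$. Their rows are distinct, since $P$ is alternating. We first show that
$$\operatorname{rk}(C/K)\ge|\mathcal S|,\qquad \operatorname{rk}(C/\mathbb Q)\ge|\mathcal S|/(p-1).\tag{8}$$

By Lemma 2.1, the forms $\omega_M\circ c_\varphi$ define a homomorphism $\operatorname{Griff}_1(J_{\overline{\mathbb Q}})\to E^{\mathcal S}$. An element $\xi\in\mathbb Z[G]$ gives an endomorphism of $J$ over $K$. The $M$-coordinate of $\xi_*\operatorname{Cer}(C)$ is
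$$\alpha_1(\xi)\,\alpha_2(\xi)\,\alpha_3(\xi)\cdot\omega_M(c_\varphi(\operatorname{Cer}C)).$$
The last factor is nonzero by Proposition 4.1(a). The characters are independent linear forms on $E[G]$, so distinct monomials in them are linearly independent functions on $\mathbb Z[G]$. Hence the images of these cycles span $E^{\mathcal S}$ over $E$. This proves the first inequality.

The sum of the $\operatorname{Gal}(K/\mathbb Q)$-conjugates of $\xi_*\operatorname{Cer}(C)$ is defined over $\mathbb Q$. For this cycle the monomial is replaced by $\sum_{h\in\mathbb F_p^\times}\prod_i(h\alpha_i)(\xi)$. These functions are independent for distinct $\mathbb F_p^\times$-orbits in $\mathcal S$. This proves the second inequality.

**Counting for $F_p$.** There are $p^4$ matrices with vanishing row and column sums. Only $O(p^3)$ of them have a zero entry or satisfy $P=0$. We show that a proportion $1-o(1)$ have level three.

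The matrices over $\mathbb R/\mathbb Z$ with vanishing row and column sums form a 4-dimensional torus, whose $p$-torsion points are the $M/p$. Let $\Omega$ be the nonempty open subset represented by real matrices with positive entries and row sums 1. The positive multiples of almost every point of the torus are dense. So for each $\epsilon>0$ there is $h_0$ such that the open set $\bigcup_{1\le h\le h_0}h^{-1}(\Omega)$ has measure greater than $1-\epsilon$.

The $p$-torsion points equidistribute as $p\to\infty$, and each $h\le h_0$ is a unit once $p>h_0$. Thus $|\mathcal S|\ge(1-o(1))\,p^4/6$.

**Counting for $C_v$.** The set $\Sigma$ has $g$ elements, and $\mathbb F_p^\times=\Sigma\sqcup(-\Sigma)$. Let $n(w)$ be the number of pairs in $\Sigma^2$ with sum $w$, so that $n(0)=0$. Pollard's inequality [Po] gives
$$\sum_w\min(m,n(w))\ge m(2g-m)\qquad(1\le m\le g).$$
The terms with $w\in\Sigma$ contribute at most $mg$. Taking $m=\lfloor g/2\rfloor$, we find at least $m(g-m)\ge(g^2-1)/4$ triples $r\in\Sigma^3$ with sum zero. At most $3g$ of them have a repeated entry.

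By (2), each remaining triple gives two elements $\pm r\otimes v$ of $\mathcal S$. Dividing by the six row orders,
$$|\mathcal S|\ge\frac13\Big(\frac{g^2-1}4-3g\Big).$$
Now apply (8). ∎

### Proof of Corollary D

Work with rational coefficients modulo algebraic equivalence. Write $[C]=\sum_{j=0}^{g-1}C_{(j)}$ for Beauville's decomposition [Be1], in which $[n]_*C_{(j)}=n^{j+2}C_{(j)}$. Then $\operatorname{Cer}(C)=2\sum_{j\ \rm odd}C_{(j)}$.

We first check that $C_{(1)}\ne0$. Since $[n]$ acts on $V$ by $n^3$, the forms $\omega_M\circ c_\varphi$ vanish on $C_{(j)}$ for $j\ge2$. So $C_{(1)}\ne0$ whenever Lemma 2.1 was applied. For $F_4$, which has genus 3, we have $\operatorname{Cer}=2C_{(1)}$. Nonvanishing of $C_{(1)}$ passes to covers, so it holds in every case.

Let $\mathsf e$ be intersection with the theta divisor, and let $\mathsf f$ be Pontryagin product with $C_{(0)}$. Up to sign, these generate the Lefschetz action of $\mathfrak{sl}_2$ on cycles [Kü, Be2], in which $C_{(1)}$ has weight $g-3$. We have $\mathsf eC_{(1)}=0$, because it is a zero-cycle of degree zero. Hence $\mathsf f^{\,i}C_{(1)}\ne0$ for $0\le i\le g-3$.

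Since $k!\,W_k=C^{*k}$, the component of index 1 of $W_k-[-1]_*W_k$ is $2\,\mathsf f^{\,k-1}C_{(1)}/(k-1)!$. This is nonzero for $1\le k\le g-2$.

Finally, the sum map $C^3\to J$ sends the modified diagonal cycle to $[3]_*C-3[2]_*C+3C$. Its component of index 1 is $6C_{(1)}\ne0$. ∎
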